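\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bbm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SO}{\textup{SO}(d)}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Large dilates of spherical configurations]{Large dilates of spherical configurations in sets of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a set of positive upper density in $\R^d$, $d\geq 2$, contains congruent copies of all large dilates of any given finite subset of a sphere in $\R^d$, for instance all large squares if $d=2$.
\end{abstract}

\maketitle

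\section{Introduction}
The upper Banach density of a measurable set $A\subseteq\R^d$, $d\geq 2$, is
\[ \overline{\delta}(A):=\limsup_{L\to\infty}\sup_{x\in\R^d}L^{-d}\,|A\cap(x+[0,L]^d)|. \]
A copy of a finite set $X\subset\R^d$ is a set $x+RX$ with $x\in\R^d$ and $R\in\SO$. We say that $X$ has the \emph{density property} in $\R^d$ if every $A$ with $\overline{\delta}(A)>0$ contains a copy of $\lambda X$ for all sufficiently large $\lambda$.

Two-point sets have this property, by Furstenberg, Katznelson, and Weiss \cite{fkw} and by Falconer and Marstrand \cite{fm}. Bourgain \cite{bou} proved it for affinely independent sets of at most $d$ points and disproved it for three-term progressions. Graham \cite{gra} disproved it for every $X$ which is not \emph{spherical}, that is, not contained in a sphere. This leaves the problem of whether Graham's obstruction is the only one.

Lyall and Magyar \cite{lm1}, \cite{lm2} established the density property for products of simplices, with one spare dimension for each factor; see also \cite{dk1}. This covers squares in $\R^4$ and $d$-cubes in $\R^{2d}$. In the plane, Kova\v{c} and Predojevi\'c \cite{kp} found rhombi of every large side length, with no control of the angle. Ziegler \cite{zie} found all large dilates of an arbitrary $X$ in any $\epsilon$-neighborhood of $A$. Finite field analogues in high dimensions appear in \cite{lmp} and, by means of higher order Fourier analysis, in \cite{sun}. Without spare dimensions the problem is recorded as open already for the equilateral triangle \cite[G14]{cfg}, \cite[Problem 7]{kov}. We solve it with no restriction on the number of points.

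\begin{theorem}\label{thm:main}
Let $d\geq2$. Every finite spherical set $X\subset\R^d$ has the density property in $\R^d$.
\end{theorem}

With \cite{gra}, this characterizes the density property. Since some class of a finite measurable coloring has positive upper density, we also have the following.

\begin{corollary}\label{cor:cubes}
In any finite measurable coloring of $\R^d$, $d\geq2$, one color class contains the $2^d$ vertices of a cube of every sufficiently large volume.
\end{corollary}

This answers a question of Kova\v{c} \cite[Problem 5]{kov}, who asked only for rectangular boxes. He also showed that one cannot ask for every volume. For bounded sets we obtain a power-type estimate on the exceptional scales.

\begin{theorem}\label{thm:cube}
Let $X\subset\R^d$ be a spherical set of $k\geq3$ points and let $\delta>0$. There is a finite $C=C(X,\delta)$ with the following property. If $A\subseteq[0,1]^d$ has measure at least $\delta$ and $0<\lambda_1<\lambda_2\leq1$, then $A$ contains a copy of $\lambda X$ for all $\lambda\in[\lambda_1,\lambda_2]$ outside a set $E$ with
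\[ \int_E\frac{d\lambda}{\lambda}\leq C\Big(\log\frac{\lambda_2}{\lambda_1}\Big)^{1-2^{-k+2}}. \]
\end{theorem}

As in \cite{bou} and \cite{cmp}, we compare the exact count of copies with a smoothed count. The comparison is Lemma~\ref{lem:equi}, and its difficulty is that an unbounded number of scales lies between the two. Our summation over these scales resembles the one that Durcik, Kova\v{c}, and Thiele \cite{dkt} used for the simplex Hilbert transform: both bound the contribution of a range of scales by a power of a non-negative quantity that telescopes. Their powers are less than one, which saves a power of the number of scales. Our telescoping quantity is the energy of a martingale of local nilsequences, and curvature raises the power to $4/3$; see \eqref{power}. Then $M$ blocks of scales with equal contributions add up to $O(M^{-1/3})$, and we may let $M\to\infty$.

Such blocks exist because no single scale contributes. This rests on the stability of local nilsequences under dilation, Lemma~\ref{lem:stable}, which is where $X$ needs to be spherical. The proof uses compactness and gives no effective constants.

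Theorem~\ref{thm:cube} is proved in Section~\ref{sec:cube}, where an estimate from \cite{dkt} is applied directly, in the manner of \cite{dk2}.

\section{Proof of Theorem~\ref{thm:main}}
Fix $X=\{a_1,\dots,a_k\}$ with $k\geq2$ distinct points. After a translation and a dilation, $|a_j|=1$ for all $j$. For a tuple $f=(f_1,\dots,f_k)$ of bounded measurable real functions on $\T^d=\R^d/\Z^d$ put
\[ \Lambda_r(f):=\int_{\SO}\int_{\T^d}\prod_{j=1}^k f_j(x+rRa_j)\,dx\,dR, \]
where $dR$ is the Haar probability measure.

\begin{lemma}\label{lem:equi}
The functions $r\mapsto\Lambda_r(f)$ with $|f_1|,\dots,|f_k|\leq1$ form an equicontinuous family on $(0,\infty)$.
\end{lemma}

For a measurable subset $A$ of a cube of side $L$ write
\[ N_A(\lambda):=L^{-d}\int_{\SO}\int_{\R^d}\prod_{j=1}^k\mathbbm{1}_A(x+\lambda Ra_j)\,dx\,dR. \]
Lemma~\ref{lem:equi} yields a non-decreasing function $\omega$ with $\omega(0+)=0$, depending only on $X$, such that
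\begin{equation}\label{modulus}
|N_A(\tau\lambda)-N_A(\lambda)|\leq\omega(|\tau-1|)\qquad\text{for }0<\lambda\leq L,\ 1/2\leq\tau\leq2.
\end{equation}
Indeed, rescale so that $\lambda=1/100$ and split the first factor over $O(L^d)$ cubes of side $1/100$. In each term the other factors can be restricted to the concentric cube of side $9/100$ and periodized, which turns the term into $\Lambda_{\tau/100}$.

We work in an ultrapower over a non-principal ultrafilter on $\mathbb{N}$. A number is \emph{limited} if it is bounded by a standard number, and \emph{appreciable} if it is positive, limited, and not infinitesimal. We write $\st$ for the standard part, $a\approx b$ if $a-b$ is infinitesimal, and $a\lesssim b$ if $a\leq Cb$ with a standard $C$.

Let us deduce Theorem~\ref{thm:main} from \eqref{modulus}. If $\overline{\delta}(A)>0$, there is a cube $Q$ of unlimited side in which $A':={}^*\!A\cap Q$ has appreciable density. Put $N(\lambda):=\st N_{A'}(\lambda)$ for standard $\lambda>0$. View $Q$ as a torus and give $Q\times{}^*\SO$ the Loeb probability measure $\mu$. The maps $T_j(x,R):=(x+Ra_j,R)$ commute and preserve $\mu$. For standard $m\in\mathbb{N}$ we have
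\[ N(m)=\mu\Big(\bigcap_{j=1}^kT_j^{-m}\big(A'\times{}^*\SO\big)\Big). \]
The Ces\`aro means of such a sequence converge by Tao's theorem \cite{tao}, and their limit $c$ is positive by the Furstenberg--Katznelson theorem \cite{fk}. For fixed $0<\epsilon<1$, the mean of $N(m)$ over $\lambda\leq m\leq(1+\epsilon)\lambda$ therefore tends to $c$. By \eqref{modulus}, $\limsup_{\lambda\to\infty}|N(\lambda)-c|\leq\omega(\epsilon)$. Thus $N(\lambda)>0$ for all large $\lambda$, and for these $\lambda$ the set $A$ contains a copy of $\lambda X$ by transfer.

For the proof of Lemma~\ref{lem:equi} we introduce a filtration. A \emph{type} consists of a connected, simply connected nilpotent Lie group $G$, a lattice $\Gamma\subset G$, a Lipschitz function $F\colon G/\Gamma\to\R$, and a degree bound. A \emph{nilsequence} of this type is a function $x\mapsto F(g(x)\Gamma)$ on a Euclidean space, where $\log g$ is a polynomial obeying the degree bound. We call such $g$ polynomial. Its coefficients are unrestricted.

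For $n\in{}^*\mathbb{N}$ let $\mathcal{N}_n$ consist of the internal functions on ${}^*\T^d$ which admit a standard finite list of types such that, on each dyadic cube of side $2^{-n}$, the function is a nilsequence of one of these types. This is an algebra. Hence its standard parts are dense in $\textup{L}^2(\mathcal{Z}_n)$, where $\mathcal{Z}_n$ is the $\sigma$-algebra they generate in the Loeb space of ${}^*\T^d$. The $\mathcal{Z}_n$ increase with $n$. We write $E_n$ for the conditional expectation onto $\mathcal{Z}_n$ and apply it to tuples coordinatewise.

We identify bounded Loeb measurable functions with limited internal representatives. The choice of representatives changes $\Lambda_r$ only infinitesimally, since
\[ |\Lambda_r(f)|\leq\|f_i\|_1\prod_{j\neq i}\|f_j\|_\infty. \]
The same bound allows us to approximate $\mathcal{Z}_n$-measurable functions, one at a time, by members of $\mathcal{N}_n$. In the next two lemmas $n$ is unlimited, $r$ is appreciable, and the $f_j$ are bounded.

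\begin{lemma}\label{lem:stable}
There is a standard integer $K\geq1$, depending only on $X$, such that $\Lambda_{\tau r}(f)\approx\Lambda_r(f)$ whenever all $f_j$ are $\mathcal{Z}_n$-measurable and $|\tau-1|\leq2^{-Kn}$.
\end{lemma}

\begin{lemma}\label{lem:vanish}
Suppose that $E_nf_i=0$ for some $i$.
\begin{itemize}
\item[(a)] The mean of $\Lambda_{\tau r}(f)$ over $\tau\in[1,1+2^{-n}]$ is infinitesimal.
\item[(b)] If all but at most one of the $f_j$ with $j\neq i$ are $\mathcal{Z}_n$-measurable, then $\Lambda_r(f)\approx0$.
\item[(c)] If $n\leq m\leq3n/2$ and all $f_j$ are $\mathcal{Z}_m$-measurable, then $\Lambda_r(f)\approx0$.
\end{itemize}
\end{lemma}

These are proved in the next two sections. We assume them for the moment.

\begin{proof}[Proof of Lemma~\ref{lem:equi}]
Let $f$ be internal with $|f_j|\leq1$ and let $r$ be appreciable. We must show $\Lambda_{\tau r}(f)\approx\Lambda_r(f)$ for $\tau\approx1$. All indices $n,m$ below are unlimited.

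Replacing the functions one at a time and iterating Lemma~\ref{lem:vanish}(c) finitely often, we get
\begin{equation}\label{nojump}
\Lambda_r(E_mf)\approx\Lambda_r(E_nf)\qquad\text{if }n\leq m\lesssim n.
\end{equation}
Use this at both radii $r$ and $\tau r$ to pass from $n$ to $\lfloor n/K\rfloor$. Then Lemma~\ref{lem:stable} gives
\begin{equation}\label{stable2}
\Lambda_{\tau r}(E_nf)\approx\Lambda_r(E_nf)\qquad\text{if }|\tau-1|\leq2^{-n}.
\end{equation}
By Lemma~\ref{lem:vanish}(a) and \eqref{stable2},
\begin{equation}\label{theta}
\Theta(n):=2^n\int_1^{1+2^{-n}}\Lambda_{\tau r}(f)\,d\tau\approx\Lambda_r(E_nf).
\end{equation}
The sequence $\Theta$ is internal, and $\Theta(n+1)\approx\Theta(n)$ by \eqref{nojump}.

The energy $\mathcal{E}(n):=\sum_j\|E_nf_j\|_2^2$ is non-decreasing and at most $k$. We claim that
\begin{equation}\label{power}
\st|\Theta(m)-\Theta(n)|\leq C\big(\mathcal{E}(m)-\mathcal{E}(n)\big)^{4/3}\qquad\text{for }n\leq m,
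\end{equation}
with a standard $C$ independent of $n$ and $m$. Put $D_j:=E_mf_j-E_nf_j$, so that $|D_j|\leq2$ and $\sum_j\|D_j\|_2^2=\mathcal{E}(m)-\mathcal{E}(n)$. Expand $\Lambda_r(E_mf)-\Lambda_r(E_nf)$ by multilinearity. The terms with one or two factors $D_j$ are infinitesimal by Lemma~\ref{lem:vanish}(b).

Consider a term containing, say, $D_1,D_2,D_3$, and write $z_j=x+rRa_j$. Spherical averaging maps $\textup{L}^{(d+1)/d}(\R^d)$ to $\textup{L}^{d+1}(\R^d)$ \cite{lit}, and hence $\textup{L}^{3/2}(\T^d)$ to $\textup{L}^3(\T^d)$. With H\"older's inequality this gives
\begin{align*}
\iint\prod_{j=1}^3|D_j(z_j)|\,dx\,dR
&\leq\prod_{1\leq i<j\leq3}\Big(\iint|D_i(z_i)D_j(z_j)|^{3/2}\,dx\,dR\Big)^{1/3}\\
&\lesssim\prod_{j=1}^3\|D_j\|_{9/4}\lesssim\prod_{j=1}^3\|D_j\|_2^{8/9},
\end{align*}
which proves \eqref{power}.

Suppose that $\eta:=\st|\Theta(m)-\Theta(n)|>0$ and let $M\in\mathbb{N}$ be standard. Since $\Theta$ is internal and has infinitesimal steps, first passage times give $n=n_0<\dots<n_M\leq m$ with $|\Theta(n_l)-\Theta(n_{l-1})|\approx\eta/M$. Raise \eqref{power} to the power $3/4$ and sum over these blocks. The energy telescopes, so
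\[ M(\eta/M)^{3/4}\leq C^{3/4}k. \]
This fails for large $M$. Hence $\st\Theta$ is constant on the unlimited integers.

For any one tuple of standard functions, $\Lambda_r$ is continuous in $r$. By transfer, $\Theta(m)\approx\Lambda_r(f)$ for sufficiently large $m$. Now \eqref{theta} shows that $\Lambda_r(f)\approx\Lambda_r(E_nf)$ for all unlimited $n$ and all appreciable $r$. Given $\tau\approx1$, choose an unlimited $n$ with $|\tau-1|\leq2^{-n}$ and apply \eqref{stable2}.
\end{proof}

\section{Proof of Lemma~\ref{lem:vanish}}
Write $\Delta_h\varphi(x):=\varphi(x)\varphi(x+h)$. The Gowers norms on a Euclidean space are given by
\[ \|\varphi\|_{\textup{U}^s}^{2^s}:=\int\Delta_{h_1}\cdots\Delta_{h_s}\varphi(x)\,dx\,dh_1\dots dh_s. \]
The lower central series of a Lie algebra is $\mathfrak{g}=\mathfrak{g}_{(0)}=\mathfrak{g}_{(1)}\supseteq\mathfrak{g}_{(2)}=[\mathfrak{g},\mathfrak{g}]\supseteq\cdots$, and similarly for groups. We use three known theorems, in their real-variable form.

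\smallskip
(I) \emph{For $s\geq2$ and $\eta>0$ there are $c>0$ and a finite list of types such that any $\varphi\colon[0,1]^d\to[-1,1]$ with $\|\varphi\|_{\textup{U}^s}\geq\eta$ satisfies $\int\varphi\psi\geq c$ for a nilsequence $\psi$ of one of these types.}

On an interval of integers this is the inverse theorem of Green, Tao, and Ziegler \cite{gtz2}, with $\psi(m)=F(a^mg_0\Gamma)$. There $G/\Gamma$ comes from a finite list and $F$ has bounded Lipschitz norm, so by the Arzel\`a--Ascoli theorem finitely many $F$ suffice. To deduce (I), approximate $\varphi$ as closely as needed by a function constant on cubes of side $1/N$. Map $\{0,\dots,N-1\}^d$ into $\Z$ by $\ell(m):=\sum_im_i(2N)^{i-1}$. This is a Freiman isomorphism onto a set of density at least $2^{-d}$ in an interval. Hence $\varphi$ correlates with $F(p(\lfloor Nx\rfloor)\Gamma)$, where $p(y)=a^{\ell(y)}g_0$.

We remove the integer part by the lifting construction of \cite[Appendix C]{gtz2}. The maps $y\mapsto\exp\sum_\alpha v_\alpha y^\alpha$ with $v_\alpha\in\mathfrak{g}_{(|\alpha|)}$ form a group $\mathcal{P}$ containing $p$. Those that send $\Z^d$ into $\Gamma$ form a lattice $\mathcal{P}_\Gamma$. The group $\R^d\ltimes\mathcal{P}$, in which $uqu^{-1}=q(\cdot+u)$, is nilpotent and has the lattice $\Gamma':=\Z^d\ltimes\mathcal{P}_\Gamma$. Fix a bump function $\theta$ of integral one supported in $(0,1)^d$, and set $F'(uq\Gamma'):=\theta(u)F(q(0)\Gamma)$ for $u\in[0,1)^d$, $q\in\mathcal{P}$. Then
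\[ F'\big((Nx)\,p\,\Gamma'\big)=\theta(Nx-\lfloor Nx\rfloor)\,F(p(\lfloor Nx\rfloor)\Gamma) \]
is the required nilsequence.

\smallskip
(II) \emph{For each finite list of types there is $s$, and for each $\eta>0$ there is $\eta'>0$, with the following property. If $\varphi\colon[0,1]\to[-1,1]$, $I$ is an interval, $\psi$ is a nilsequence on $\R$ of a listed type, and $|\int_I\varphi\psi|\geq\eta$, then $\|\varphi\|_{\textup{U}^s}\geq\eta'$.}

This is the converse of the inverse theorem \cite[Appendix G]{gtz1}. One approximates $\mathbbm{1}_I$ by a Lipschitz function on $\R/2\Z$ and passes to Riemann sums.

\smallskip
A \emph{box} of rank $m$ is the distribution of $t_1u_1+\dots+t_mu_m$, where $u_l\in\R^d$ and the $t_l$ are independent and uniform in $[-1,1]$. Boxes are added as independent random vectors. For $f$ on $\T^d$ put
\[ \|f\|_{Q_1,\dots,Q_s}^{2^s}:=\E\int_{\T^d}\Delta_{h_1-h_1'}\cdots\Delta_{h_s-h_s'}f, \]
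where $h_l,h_l'$ are drawn independently from $Q_l$.

(III) \emph{For all $s,m$ and $\eta>0$ there is $\epsilon>0$ with the following property. Let $(Q_1,\dots,Q_s)$ be a random tuple of boxes of rank at most $m$, let $(Q_1',\dots,Q_s')$ be an independent copy, and let $|f|\leq1$. If $\E\|f\|_{Q_1,\dots,Q_s}\geq\eta$, then $\E\|f\|_{(\epsilon Q_l+\epsilon Q'_{l'})_{1\leq l,l'\leq s}}\geq\epsilon$.}

This is the concatenation theorem of Tao and Ziegler in the form of their Bessel inequality for box norms \cite[Theorem 1.24]{tz}. It is stated there for finite families of generalized progressions, with bounds depending only on $s$ and $m$, so it passes to our setting by Riemann sums.

\begin{lemma}\label{lem:crit}
Let $b_1,\dots,b_s$ be standard non-zero vectors and let $2^n\rho$ be appreciable. If $|f|\leq1$ and $E_nf=0$, then
\[ \int_{\SO}\int_{[-1,1]^s}\Big|\int_{\T^d}\Delta_{t_1\rho Rb_1}\cdots\Delta_{t_s\rho Rb_s}f\,\Big|\,dt\,dR\approx0. \]
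\end{lemma}

\begin{proof}
Suppose not. Let $Q_l(R)$ be the box of rank one generated by $\rho Rb_l$. Since $|\int\varphi|\leq\|\varphi\|_Q$ for every box $Q$, the mean of $\|f\|_{Q_1(R),\dots,Q_s(R),Q_1(R)}$ over $R$ is appreciable. Apply (III) $d$ times. We obtain a box norm of some standard order $S$, with appreciable mean over independent rotations $R_1,\dots,R_{2^d}$, in which each box has the form $\sum_{\nu\leq2^d}\epsilon Q_{l_\nu}(R_\nu)$ with standard $\epsilon>0$.

Outside a set of rotations of arbitrarily small standard probability, all the determinants $\det(R_1b_{l_1},\dots,R_db_{l_d})$ exceed a standard positive constant in absolute value. Then each box has density $O(\rho^{-d})$ and support in a ball of radius $O(\rho)$. Consequently, for some standard $C$,
\begin{equation}\label{localU}
\int_{|h_1|,\dots,|h_S|\leq C}\Big|\int_{\T^d}\Delta_{2^{-n}h_1}\cdots\Delta_{2^{-n}h_S}f\,\Big|\,dh
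\end{equation}
is appreciable.

For a dyadic cube $Q$ of side $2^{-n}$, let $f_Q$ be $f\mathbbm{1}_Q$ rescaled to the unit cube. Split each of the $2^S$ factors in \eqref{localU} over such cubes. Once the cube of the first factor is fixed, there are $O(1)$ choices for the others. The Gowers--Cauchy--Schwarz inequality
\[ \int\Big|\int\prod_{\sigma\in\{0,1\}^S}\varphi_\sigma(x+\sigma\cdot h)\,dx\Big|^2dh\leq\prod_\sigma\|\varphi_\sigma\|_{\textup{U}^{S+1}}^2 \]
bounds \eqref{localU} by a constant times the mean of $\|f_Q\|_{\textup{U}^{S+1}}$ over $Q$. Apply (I) on the cubes where this norm exceeds a suitable standard threshold, and take the zero function on the other cubes. We get $\psi\in\mathcal{N}_n$ with $\int f\psi$ appreciable, contradicting $E_nf=0$.
\end{proof}

Next we remove the other functions one after another. Call a measurable function $\psi(x,t)$ on $\T^d\times\R$ a \emph{weight} if each $\psi(x,\cdot)$ is a nilsequence whose type belongs to a given finite list. We claim that there are indices $j_1,\dots,j_s\in\{2,\dots,k\}$, depending only on $k$ and the list, such that
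\begin{equation}\label{weights}
\Big|\int_I\int_{\T^d}f(x)\prod_{j=2}^k\psi_j(x+tu_j,t)\,dx\,dt\Big|\geq\eta
\end{equation}
implies
\[ \int_{[-1,1]^s}\Big|\int_{\T^d}\Delta_{t_1u_{j_1}}\cdots\Delta_{t_su_{j_s}}f\,\Big|\,dt\geq\eta'. \]
Here $|f|\leq1$, the $\psi_j$ are weights, $u_j\in\R^d$, $I\subseteq[0,1]$ is an interval, and $\eta'>0$ depends only on $\eta$, $k$, and the list.

For $k=1$ this is trivial with $s=0$. For $k\geq2$ replace $x$ by $x-tu_k$. For a set of $x$ of measure bounded below, the function
\[ \varphi_x(t):=\mathbbm{1}_I(t)f(x-tu_k)\prod_{j=2}^{k-1}\psi_j(x+t(u_j-u_k),t) \]
correlates with the nilsequence $\psi_k(x,\cdot)$. By (II), $\int\|\varphi_x\|_{\textup{U}^S}^{2^S}\,dx$ is bounded below, where $S$ depends only on the list. Expand this integral and undo the change of variables. For a set of $h\in[-1,1]^S$ of measure bounded below, we obtain an inequality \eqref{weights} with $k-1$ in place of $k$, a subinterval of $I$, and the functions
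\[ \prod_{\sigma\in\{0,1\}^S}f(x-(\sigma\cdot h)u_k),\qquad
\prod_{\sigma\in\{0,1\}^S}\psi_j\big(x+(\sigma\cdot h)(u_j-u_k),\,t+\sigma\cdot h\big). \]
The latter are weights for a new finite list, so the claim follows by induction.

Combine the claim with Lemma~\ref{lem:crit}. If $E_nf=0$, $2^n\rho$ is appreciable, and $b_2,\dots,b_k$ are standard and non-zero, then
\begin{equation}\label{linear}
\int_{\SO}\int_0^1\int_{\T^d}f(x)\prod_{j=2}^k\psi_{j,R}(x+t\rho Rb_j,t)\,dx\,dt\,dR\approx0
\end{equation}
for any internal family of weights $\psi_{j,R}$ with a standard list of types.

\begin{proof}[Proof of Lemma~\ref{lem:vanish}]
We may assume $i=1$ and $|f_j|\leq1$.

(a) The mean in question is \eqref{linear} with $\rho=r2^{-n}$, $b_j=a_j-a_1$, and $\psi_{j,R}(x,t)=f_j(x+rRb_j)$. These are weights, since all constants in $[-1,1]$ are nilsequences of one type, with $F(u)=\cos2\pi u$ on $\R/\Z$.

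(c) For a skew-symmetric matrix $Y$ let
\[ \kappa(Y):=(1+Y/2)(1-Y/2)^{-1}\in\SO. \]
Fix a standard $Y$ such that $b_j:=Y(a_j-a_1)\neq0$ for all $j\geq2$. Let $\tau(t)$ be the product of $\det(1-tY/2)$ and the Taylor polynomial of degree $2K$ of its reciprocal. Then $\tau(t)=1+O(t^{2K+1})$, and
\[ P(t):=\tau(t)\kappa(tY)=1+tY+O(t^2) \]
is a polynomial. For $0\leq t\leq2^{-n}$ we have $|\tau(t)-1|\leq2^{-Km}$. By Lemma~\ref{lem:stable} and the invariance of Haar measure,
\[ \Lambda_r(f)\approx\Lambda_{\tau(t)r}(f)=\iint f_1(x)\prod_{j=2}^kf_j\big(x+rRP(t)(a_j-a_1)\big)\,dx\,dR. \]
Average over $t$. The result has the form \eqref{linear} with $\rho=r2^{-n}$ and
\[ \psi_{j,R}(x,2^nt)=f_j\big(x+rR(P(t)-tY)(a_j-a_1)\big). \]
We may assume $f_j\in\mathcal{N}_m$ for $j\geq2$. As $t$ varies, the argument on the right moves by $O(2^{-2n})$, which is infinitesimal compared with $2^{-m}$. So it stays in one dyadic cube of side $2^{-m}$, except for $x$ in a set of infinitesimal measure. After a modification on that set $\psi_{j,R}$ is a weight, and \eqref{linear} applies.

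(b) We may assume $f_j\in\mathcal{N}_n$ for $j\geq3$. The Cauchy--Schwarz inequality in the argument of $f_2$ gives
\[ \Lambda_r(f)^2\leq\iint\Big|\int_{\T^d}\Delta_hf_1(x)\,W_{R,R'}(x)\,dx\Big|\,dR\,dR', \]
where $h=r(R'-R)(a_1-a_2)$ and $W_{R,R'}$ is a product of translates of $f_3,\dots,f_k$. Any segment of length $2^{-n}$ splits into $O(1)$ pieces on which $W_{R,R'}$ is a nilsequence from a fixed list of types. Take $s$ from (II), and for $|u|=2^{-n}$ put
\[ V(h,u):=\int_{\T^d}\big\|\mathbbm{1}_{[0,1]}(t)\,\Delta_hf_1(x+tu)\big\|_{\textup{U}^s(dt)}^{2^s}\,dx\geq0. \]
If $\Lambda_r(f)$ is not infinitesimal, then by (II) there is a standard $\eta'>0$ such that, with appreciable probability in $h$, we have $V(h,u)\geq\eta'$ for all $u$. The distribution of $h/r$ is standard and absolutely continuous, being a convolution of two spherical measures. Hence
\[ \int_{\T^d}V(h,u)\,dh\leq\int_{[-1,1]^s}\Big(\int_{\T^d}\Delta_{t_1u}\cdots\Delta_{t_su}f_1\Big)^2dt \]
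is bounded below by a standard positive constant, uniformly in $u$. This contradicts Lemma~\ref{lem:crit}.
\end{proof}

\section{Proof of Lemma~\ref{lem:stable}}
The essential point is that $K$ must not depend on the types of the nilsequences. We begin with equidistribution.

Let $B$ be the closed unit ball of a Euclidean space, and let $\|\cdot\|$ be the supremum norm on the unit ball. An \emph{admissible} function is a quotient of internal polynomials of standard degree whose denominator is $\approx1$ on $B$. Admissible functions form an algebra closed under differentiation. If $P\neq0$ is admissible, then $P/\|P\|$ is infinitesimally close to a non-zero standard polynomial, together with all derivatives of standard order.

Let $G/\Gamma$ be a standard nilmanifold as above. A map $p\colon{}^*\!B\to{}^*G$ is admissible, or limited, if $\log p$ is. Its \emph{law} is the standard probability measure on $B\times G/\Gamma$ obtained as the standard part of the distribution of $(y,p(y)\Gamma)$ for uniform $y$. A \emph{character} is a standard continuous homomorphism $\chi\colon G\to\R$ with $\chi(\Gamma)\subseteq\Z$. We call $p$ \emph{irrational} if $\chi\circ p$ has unlimited oscillation for every character $\chi\neq0$. A closed connected subgroup $H$ is \emph{rational} if $H\cap\Gamma$ is a lattice in $H$.

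The next lemma is a variant for rational functions of the equidistribution and factorization theorems of Green and Tao \cite{gt}.

\begin{lemma}\label{lem:factor}
Let $p$ be admissible.
\begin{itemize}
\item[(a)] If $p$ is irrational, its law is the product of the normalized Lebesgue and Haar measures.
\item[(b)] In general $p=\varepsilon q\gamma$, where $\varepsilon$ is admissible and limited, $\gamma\in{}^*\Gamma$, and $q$ is an irrational admissible map into a standard rational subgroup $H$, with $q(0)=1$. If $p(0)=1$, then $\gamma=1$. If $p$ is polynomial, so are $\varepsilon$ and $q$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We induct on $\dim G$, the trivial group being clear. Let $\mu$ be the law. By induction its image in $B\times G/N\Gamma$ is the product measure for every non-trivial normal rational subgroup $N$, in particular for the center. It suffices to find one such $N$ that preserves $\mu$.

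Choose the partial derivative $\partial$ that maximizes $M:=\|(\partial p)p^{-1}\|$. Irrationality makes $M$ unlimited, and $v:=\st\big(M^{-1}(\partial p)p^{-1}\big)$ is a non-zero polynomial with values in $\mathfrak{g}$. For standard $t$, shifting $y$ by $t/M$ in the chosen direction multiplies $p(y)$ on the left by an element $\approx\exp(tv(y))$. So $\mu$ is invariant under the flow
\[ (y,g\Gamma)\mapsto\big(y,\exp(tv(y))g\Gamma\big). \]

Let $\mathfrak{n}$ be the smallest rational subspace containing all vectors $\Ad(g^{-1})v(y)$. It is $\Ad(\Gamma)$-invariant, hence an ideal, and we put $N:=\exp\mathfrak{n}$. For a rational subalgebra $\mathfrak{h}\not\supseteq\mathfrak{n}$, the condition $\Ad(g^{-1})v(y)\in\mathfrak{h}$ defines a proper algebraic subset of $B\times G$. The union of these countably many sets is invariant under the center and under $\Gamma$ on the right. By induction it is therefore $\mu$-null. At any other point, $\mathfrak{n}$ is the smallest rational subalgebra containing $\Ad(g^{-1})v(y)$. By the classical theorem on nilflows \cite{agh}, the orbit of that point equidistributes in $gN\Gamma/\Gamma=Ng\Gamma/\Gamma$. Averaging along the flow shows that $\mu$ is $N$-invariant.

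(b) Using a bounded fundamental domain containing $1$, write $p(0)=\varepsilon_0\gamma$, and start with $q=\varepsilon_0^{-1}p\gamma^{-1}$ and $H=G$. If $\chi\circ q$ is limited for some character $\chi\neq0$ of $H$, fix a standard $v\in\mathfrak{h}$ with $\chi(\exp v)=1$. Replace $q$ by $\exp(-\chi(q)v)\,q$ and $H$ by $\ker\chi$. The process stops after at most $\dim G$ steps.
\end{proof}

From now on $B$ is the unit ball of pairs $y=(x,Y)$, where $x\in\R^d$ and $Y$ is skew-symmetric. For an infinitesimal $\rho>0$ put
\[ w_j(y,\tau):=x+\rho^{-1}\big(\tau\kappa(\rho Y)a_j-a_j\big). \]
These functions are admissible in $y$, and $w_j(y,\tau)\approx x+Ya_j$ if $|\tau-1|\leq\rho^2$.

\begin{lemma}\label{lem:relation}
There is a standard $D$, depending only on $X$, with the following property. Let $L_j\colon V_j\to V$ be standard linear maps of finite-dimensional spaces, let $P_j$ be internal $V_j$-valued polynomials of standard degree, and put
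\[ \Phi(y,\tau):=\sum_{j=1}^kL_jP_j(w_j(y,\tau)). \]
If $\|\Phi(\cdot,1)\|\leq M$, then the $P_j$ can be replaced by polynomials of norm $\lesssim M\rho^{-D}$ without changing $\Phi(y,\tau)$ for any $y$ and $\tau$.
\end{lemma}

\begin{proof}
We first establish two standard facts about sums
\[ \Psi(x,R,\tau)=\sum_{j=1}^kQ_j(x+\tau Ra_j),\qquad Q_j\text{ polynomials}. \]

The first is that $\Psi$ vanishes identically if it vanishes for $\tau=1$. Since all $a_j$ are unit vectors, the formula for the Laplacian in polar coordinates gives
\[ \sum_l\partial_{x_l}^2\Psi=\big(\partial_\tau^2+(d-1)\tau^{-1}\partial_\tau+\tau^{-2}\Omega\big)\Psi, \]
where $\Omega$ is the Casimir operator of $\SO$. If $\Psi\neq0$, take a non-zero $x$-derivative of maximal order. It is independent of $x$, so it equals a finite sum $\sum_l\tau^lS_l(R)$, and the equation says that $\Omega S_l=-l(l+d-2)S_l$. These eigenvalues are distinct. Thus $\sum_lS_l=0$ forces all $S_l$ to vanish, a contradiction.

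The second fact is that there are $m$ and $D_0$, depending only on $X$, such that for $|\alpha|>m$ the value $\partial^\alpha Q_j(a_j)$ is a fixed linear combination of derivatives of $\Psi(x,\kappa(Y),1)$ at the origin, of orders at most $|\alpha|+D_0$. To see this, note that
\[ \partial_Y^\beta\Psi(x,\kappa(Y),1)\big|_{Y=0}=\sum_j\big(c_{\beta j}(\partial)Q_j\big)(x+a_j), \]
with the polynomials $c_{\beta j}(\xi):=\partial_Y^\beta\exp\big(\xi\cdot(\kappa(Y)a_j-a_j)\big)\big|_{Y=0}$. Let $\xi\in\mathbb{C}^d\setminus\{0\}$. The functions $\xi\cdot R(a_i-a_j)$, $i\neq j$, are non-constant on $\SO$, and hence along a generic curve $R=R_0e^{tY}$. Exponentials of entire functions with non-constant differences are linearly independent \cite{bor}. So the analytic functions $R\mapsto e^{\xi\cdot Ra_j}$ are linearly independent, and the matrix $(c_{\beta j}(\xi))$ has rank $k$. By the Nullstellensatz, the ideal generated by its $k\times k$ minors contains all monomials of some degree $m+1$. Cramer's rule expresses $\partial^\alpha Q_j(x+a_j)$ with $|\alpha|=m+1$ through finitely many derivatives of $\Psi$. Differentiating in $x$ gives the fact.

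Now take $Q_j(z):=L_jP_j((z-a_j)/\rho)$, so that $\Phi(y,\tau)=\Psi(\rho x,\kappa(\rho Y),\tau)$. By admissibility, the derivatives of order $l$ of $\Psi(x,\kappa(Y),1)$ at the origin are $O(M\rho^{-l})$. By the second fact, the terms of $L_jP_j$ of degree greater than $m$ have coefficients $O(M\rho^{-D_0})$. Using a standard right inverse of $L_j$ on its image, we may assume the same of $P_j$.

After subtracting these terms we are left with the case $\deg P_j\leq m$, with $M$ replaced by $O(M\rho^{-D_0})$. The polynomials of degree at most $m$ in $x$ and the entries of $R$ restrict to a finite-dimensional space of analytic functions on $\R^d\times\SO$. They are therefore determined by their derivatives at $(0,1)$ up to an order $D_1=D_1(m,d)$. So each coordinate of $\Psi(\cdot,\cdot,1)$ has norm $O(M\rho^{-D_0-D_1})$ in this space. Moreover, $\Psi(\cdot,\cdot,1)$ lies in the image of the standard linear map
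\[ (P_j')_j\mapsto\sum_jL_jP_j'(x+Ra_j),\qquad\deg P_j'\leq m. \]
Choose a preimage of norm $O(M\rho^{-D_0-D_1})$ and replace $P_j(w)$ by $P_j'(a_j+\rho w)$. This preserves $\Phi$ for $\tau=1$ and, by the first fact, for all $\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
We may assume $f_j\in\mathcal{N}_n$. Put $\rho:=2^{-2n}$ and suppose $|\tau-1|\leq\rho^2$. By invariance of the measures, $\Lambda_{\tau r}(f)$ is the mean over $(x_0,R_0)\in{}^*(\T^d\times\SO)$ of
\begin{equation}\label{localcount}
\frac{1}{|B|}\int_B\prod_{j=1}^kf_j\big(z_j+r\rho R_0w_j(y,\tau)\big)\,dy,\qquad z_j:=x_0+rR_0a_j.
\end{equation}
We will show that, for Loeb almost every $(x_0,R_0)$, the standard part of \eqref{localcount} is constant for $|\tau-1|\leq\rho^C$, where $C$ depends only on $X$.

\emph{Step 1. Generic position.} Almost surely, the distance from each $z_j$ to the boundary of its dyadic cube is an unlimited multiple of $\rho$. Then $w\mapsto f_j(z_j+r\rho w)$ is a single nilsequence for limited $w$. Apply Lemma~\ref{lem:factor}(b) to it and then rotate the variable. We obtain
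\[ f_j(z_j+r\rho R_0w)=F_j\big(\varepsilon_j(w)g_j(w)\Gamma_j\big), \]
where $\varepsilon_j$ is polynomial and limited, and $g_j$ is an irrational polynomial map into a rational subgroup $G_j$, with $g_j(0)=1$. Almost surely the following also holds.
\begin{itemize}
\item[($*$)] If $i\neq j$ and $P=\chi\circ g_j$ for a character $\chi\neq0$ of $G_j$, then $\st(P/\|P\|)$ is not invariant under all translations orthogonal to $a_i-a_j$.
\end{itemize}
Indeed, $z_j$ and $R_0$ are independent. The procedure in Lemma~\ref{lem:factor}(b) involves only countably many standard choices. So, before the rotation, $P$ is the member $P_{z_j}$ of one of countably many internal families of polynomials vanishing at $0$. Fix $P_z\neq0$ and a standard $\epsilon>0$, and consider the hyperplanes in which every unit vector $u$ satisfies $\|\partial_uP_z\|\leq\epsilon\|P_z\|$. Any two of them meet at an angle $O(\epsilon)$. Thus $(R_0(a_i-a_j))^\perp$ is one of them with probability $O(\epsilon)$, and each family contributes a null set.

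Fix such $(x_0,R_0)$. Let $G:=\prod_jG_j$, with the product $\Gamma$ of the induced lattices, and put
\[ p_\tau(y):=\big(g_j(w_j(y,\tau))\big)_{j=1}^k. \]
The standard part of \eqref{localcount} is the integral of one fixed continuous function against the law of $p_\tau$. It suffices to show that $p_\tau$ and $p_1$ have the same law.

\emph{Step 2. Bounding the nilpotency step.} Let $H$ be the subgroup that Lemma~\ref{lem:factor}(b) assigns to $p_\tau$. We claim that $H$ projects onto $G_i\times G_j$ for all $i\neq j$. Otherwise a non-zero character $(\chi_i,\chi_j)$ annihilates the projection, and $\chi_i(g_i(w_i))+\chi_j(g_j(w_j))$ has limited oscillation. Suppose that $\chi_j\circ g_j$ has the larger of the two norms, which is unlimited. Dividing by this norm and taking standard parts gives a polynomial identity
\[ P_i(x+Ya_i)+P_j(x+Ya_j)=\text{const}. \]
So $P_j$ is invariant under all translations $Y(a_j-a_i)$. These fill $(a_j-a_i)^\perp$, contradicting ($*$).

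Given $v_2,\dots,v_k\in\mathfrak{g}_1$, we can therefore choose for each $i\geq2$ an element of $\mathfrak{h}$ with first component $v_i$ and $i$-th component zero. The iterated bracket of these elements vanishes in every component but the first. By symmetry, $H$ contains $G_{(k-1)}$. By Lemma~\ref{lem:factor}, the law of each $p_\tau$ is invariant under this normal subgroup, so we may pass to the quotient. We thus assume that $G_{(k-1)}$ is trivial. Now the Baker--Campbell--Hausdorff formula has degree less than $k$.

\emph{Step 3. A factorization for all $\tau$.} Write $p_1=\varepsilon q$ as in Lemma~\ref{lem:factor}(b), with $q$ irrational in $H$. Call a map of $(y,\tau)$ \emph{split} if it has the form $(s_j(w_j(y,\tau)))_j$ with polynomial maps $s_j$ into $G_j$, and call $\max_j\|\log s_j\|$ its size. Split maps form a group containing $p$.

Let $H_l:=HG_{(l)}$. We construct split maps $e_l$, $1\leq l\leq k-1$, such that $e_l^{-1}p$ takes values in $H_l$ for all $y$ and $\tau$. They will have size $\lesssim\rho^{-C_l}$, with $C_l$ depending only on $X$.

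Take $e_1=1$. Given $e_l$, let $L\colon\mathfrak{g}\to\mathfrak{g}/\mathfrak{h}_{l+1}$ be the quotient map. Since $[\mathfrak{h}_l,\mathfrak{h}_l]\subseteq\mathfrak{h}_{l+1}$, the map $L\circ\log$ is a homomorphism on $H_l$ with kernel $H_{l+1}$. For $\tau=1$ we have $e_l^{-1}p=(e_l^{-1}\varepsilon)q$ with $q$ in $H_{l+1}$, so
\[ L\log(e_l^{-1}p)=L\log(e_l^{-1}\varepsilon)=O(\rho^{-kC_l}). \]
Lemma~\ref{lem:relation} provides a split map $e'$ of size $\lesssim\rho^{-kC_l-D}$ with $L\log e'=L\log(e_l^{-1}p)$ for all $y$ and $\tau$. This identity shows that $e'$ takes values in $H_l$, and then that $e_{l+1}:=e_le'$ is as required.

For $l=k-1$ we obtain $p_\tau=e_\tau b_\tau$, where the subscript again denotes dependence on $\tau$. Here $e$ and $b$ are split, $b$ takes values in $H$, and $e$ has size $\lesssim\rho^{-C'}$ with $C'=C'(X)$.

\emph{Step 4. Comparing the laws.} Let $C:=(k+1)C'+D+2$ and $|\tau-1|\leq\rho^C$. Write $e^0$ and $b^0$ for the values of $e$ and $b$ at $\tau=1$. The map $c:=\varepsilon^{-1}e^0=q(b^0)^{-1}$ takes values in $H$, and $\|\log c\|\lesssim\rho^{-kC'}$. Put $q_\tau:=cb_\tau$. Then
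\[ p_\tau=\big(e_\tau(e^0)^{-1}\big)\,\varepsilon\,q_\tau. \]
The first factor is $\approx1$, since its logarithm is $O(\rho^{-(k+1)C'-1}|\tau-1|)$. By Lemma~\ref{lem:factor}(a), it remains to check that $q_\tau$ is irrational in $H$.

Let $\chi\neq0$ be a character of $H$ and let $M$ be the oscillation of $\chi\circ q$, which is unlimited. The function $\Phi:=\chi\circ b$ is a linear functional of $\log b$, so it has the form in Lemma~\ref{lem:relation}, even after subtracting a constant. Its oscillation for $\tau=1$ is $O(M+\rho^{-kC'})$. That lemma gives
\[ \|\chi\circ q_\tau-\chi\circ q\|=\|\Phi(\cdot,\tau)-\Phi(\cdot,1)\|\lesssim(M+\rho^{-kC'})\rho^{-D-1}|\tau-1|\lesssim\rho M. \]
Hence $\chi\circ q_\tau$ has unlimited oscillation. The lemma follows with any integer $K\geq2C$.
\end{proof}

\section{Subsets of the unit cube}\label{sec:cube}
Let $g(u):=e^{-\pi u^2}$ and $h:=g'$, and write $\varphi_t(u):=t^{-1}\varphi(u/t)$. We use the following consequence of \cite[Lemma 3]{dkt}, obtained from its top-level case by moving integrals inside the absolute value. Let $k\geq3$, and for $1\leq j\leq k$ let $F_j$ be a function of all the variables $x_1,\dots,x_k$ except $x_j$. If $\log(t_2/t_1)>1$, then
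\begin{multline}\label{dktest}
\int_{t_1}^{t_2}\int_\R\Big|\int_{\R^k}\Big(\prod_{j=1}^kF_j\Big)h_t(x_1+\dots+x_k-v)\,dx\Big|\,g_{2t}(v)\,dv\,\frac{dt}{t}\\
\leq C_k\Big(\log\frac{t_2}{t_1}\Big)^{1-2^{-k+2}}\prod_{j=1}^k\|F_j\|_{p_j},
\end{multline}
where $p_1=2^{k-1}$ and $p_j=2^{k-j+1}$ for $j\geq2$, so that $\sum_j1/p_j=1$.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Constants may depend on $X$ and $\delta$. We may assume $|a_j|=1$ and $\log(\lambda_2/\lambda_1)>1$. Regard $A$ as a subset of the torus $(\R/10\Z)^d$. For $u\in\R$ let $N(u)$ be the mean of $\prod_j\mathbbm{1}_A(z+uRa_j)$ over $z$ in this torus and $R\in\SO$. For $0<u\leq2$ we have $N(u)=10^{-d}N_A(u)$. Let $E$ be the set of zeros of $N$ in $[\lambda_1,\lambda_2]$.

Apply \eqref{dktest} to
\[ F_j=\mathbbm{1}_A\Big(z+\sum_lx_lR(a_j-a_l)\Big)\prod_{l\neq j}\mathbbm{1}_{[-L,L]}(x_l). \]
Average over $z$ and $R$, divide by $L^{k-1}$, and let $L\to\infty$. This gives
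\begin{equation}\label{cancel}
\int_{t_1}^{t_2}\int_\R|N*h_t|(v)\,g_{2t}(v)\,dv\,\frac{dt}{t}\lesssim\Big(\log\frac{t_2}{t_1}\Big)^{1-2^{-k+2}}.
\end{equation}

The uniform Furstenberg--Katznelson theorem \cite{bhmp} provides $M$ and $c_0>0$, depending only on $k$ and a lower bound for $\mu(S)$, such that for any commuting measure preserving maps $T_1,\dots,T_k$ of a probability space one has $\sum_{m=1}^M\mu(\bigcap_jT_j^{-m}S)\geq c_0$. Hence $\sum_{m=1}^MN(mu)\geq c_0$ for all $u$. Integrating over $0\leq u\leq\lambda/M$ gives
\[ (N*g_\lambda*g_\lambda)(\lambda)\geq2c\qquad\text{for all }\lambda>0, \]
with $c=c(X,\delta)>0$. On the other hand, by \eqref{modulus} there is $\epsilon=\epsilon(X,\delta)\in(0,1)$ such that $(N*g_{\epsilon\lambda}*g_{\epsilon\lambda})(\lambda)\leq c$ for all $\lambda\in E$.

We have $\pi t\partial_t(g_t*g_t)=h_t*h_t$, and $|h_t(\lambda-v)|\lesssim g_{2t}(v)$ for $\epsilon\lambda\leq t\leq\lambda$. Therefore every $\lambda\in E$ satisfies
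\[ 1\lesssim\int_{\epsilon\lambda}^{\lambda}\int_\R|N*h_t|(v)\,g_{2t}(v)\,dv\,\frac{dt}{t}. \]
Integrate over $E$ against $d\lambda/\lambda$ and apply \eqref{cancel} with $t_1=\epsilon\lambda_1$ and $t_2=\lambda_2$.
\end{proof}

\end{document}
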